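\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{Nodal domains of drums with rough boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer Hoffmann-Ostenhof's question on the unboundedness of the Dirichlet nodal count for finitely connected planar H\"older domains, for domains with continuous boundary, and for star-shaped domains. In every eigenbasis, some eigenfunction of frequency at most $\lambda$ has at least $\lambda^{1/2-o(1)}$ nodal domains. The proof bounds the nodal count from below by a positive two-point boundary correlation at imaginary frequency.
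\end{abstract}
\maketitle

\section{Introduction and statement of results}
Let $\Omega\subset\mathbb{R}^2$ be a bounded domain, and let $\{u_j\}$ be a real orthonormal basis of $L^2(\Omega)$ with $u_j\in H^1_0(\Omega)$, $-\Delta u_j=\lambda_j^2u_j$ and $0<\lambda_1\leq\lambda_2\leq\cdots$. Write $N(u_j)$ for the number of nodal domains of $u_j$, that is, of components of $\{u_j\neq0\}$. Courant's theorem says that $N(u_j)\leq j$. No growing lower bound holds for all eigenfunctions, since the square has infinitely many with two nodal domains \cite{Stern}. Hoffmann-Ostenhof \cite{HO} asked whether one always has at least
\begin{equation}\label{eq:HO}
\limsup_{j\to\infty}N(u_j)=\infty.
\end{equation}

Ghosh, Reznikov, and Sarnak \cite{GRS} obtained nodal domains of Maass forms from sign changes along a line of symmetry. Jung and Zelditch \cite{JZ} used the boundary in place of that line, and proved that $N(u_j)\to\infty$ along a subsequence of density one on non-positively curved surfaces with concave boundary. Hezari \cite{Hezari} extended this to ergodic billiards with piecewise smooth boundary. For closed surfaces with a reflection, Jang and Jung \cite{JJ} deduced growth from quantum unique ergodicity, and Zelditch \cite{Z} obtained a logarithmic rate in negative curvature. These arguments depend on smoothness and on the equidistribution of eigenfunctions.

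Here we consider domains that may be too rough to have a billiard flow at all. We call $\Omega$ \emph{finitely connected} if its complement has finitely many components, none of which is a point. (Punctures do not affect the Dirichlet problem.) Let $\delta(x)=\operatorname{dist}(x,\partial\Omega)$, and let $k_\Omega$ be the quasihyperbolic distance, with length element $|dx|/\delta(x)$. Then $\Omega$ is a \emph{H\"older domain} if for some $x_0\in\Omega$ and $C,C'>0$,
\begin{equation}\label{eq:holder}
k_\Omega(x_0,x)\leq C\log\frac1{\delta(x)}+C'\qquad(x\in\Omega).
\end{equation}
For simply connected $\Omega$, this means that the Riemann map from the disc is H\"older continuous \cite{BP}. John domains, and in particular quasidiscs, are H\"older domains \cite{GM}. We say that $\Omega$ has \emph{continuous boundary} if near each boundary point it is, after a rotation, the region below the graph of a continuous function. Such domains are finitely connected, as are star-shaped ones. Put
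\[
N^*(\lambda)=\max_{\lambda_j\leq\lambda}N(u_j).
\]

\begin{theorem}\label{thm:main}
Suppose that $\Omega$ is a finitely connected H\"older domain, or has continuous boundary, or is star-shaped. Fix $\nu<1/2$. Then $N^*(\lambda)\gg\lambda^\nu$ for all large $\lambda$, uniformly in the choice of eigenbasis.
\end{theorem}

The exponent does not depend on the size of the boundary, which in the star-shaped case may have positive area. If the boundary is not too large, no condition on its shape is needed.

\begin{theorem}\label{thm:box}
Suppose that $\Omega$ is finitely connected and that $\partial\Omega$ has upper box dimension $d<3/2$. Fix $\nu<3/2-d$. Then $N^*(\lambda)\gg\lambda^\nu$ for all large $\lambda$.
\end{theorem}

\begin{corollary}
For every domain in Theorems \ref{thm:main} and \ref{thm:box}, \eqref{eq:HO} holds in every eigenbasis. In particular it holds for the Koch snowflake and for every quasidisc.
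\end{corollary}

\begin{remark}
We do not settle \eqref{eq:HO} for all bounded planar domains. Infinitely connected domains are not covered. Neither are those finitely connected domains whose boundary has dimension at least $3/2$ and forms so many long thin channels that Theorem \ref{thm:beam} below gives nothing.
\end{remark}

\section{Boundary correlations and sign changes}
This section explains the plan informally. Nothing in it is used in the proofs.

\subsection{Background for a smooth boundary}
Let $w_j=\lambda_j^{-1}\partial_nu_j$ on $\partial\Omega$, and let $\mathbb{E}$ denote the average over $\lambda_j\asymp\lambda$. By planarity, $w_j$ changes sign $O(N(u_j))$ times. As in \cite{GRS,JZ}, one may compare $\int|w_j|$ with the integrals of $w_j$ over arcs $I$. The latter have mean square $O(|I|/\lambda)$. So if every $w_j$ has at most $N$ sign changes, then up to logarithms
\begin{equation}\label{eq:heur}
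\mathbb{E}\Big(\int_{\partial\Omega}|w_j|\Big)^2\ll\frac N\lambda.
\end{equation}

Sign changes can also be detected by a two-point correlation, as in Jang--Jung \cite{JJ} and Jung--Young \cite{JY}. There the two points are a few wavelengths apart, and one uses that the Bessel function $J_0$ takes negative values. We use instead its slow decay. If $p,p'\in\partial\Omega$ face each other across $\Omega$, then $\mathbb{E}\,e^{i\lambda_j|p-p'|}w_j(p)w_j(p')$ has size $\lambda^{-1/2}$. Hence $\mathbb{E}|w_j(p)w_j(p')|\gg\lambda^{-1/2}$. Integrating in $p,p'$ and comparing with \eqref{eq:heur}, we find that $N$ is at least about $\lambda^{1/2}$.

\subsection{Passing to a rough boundary}
On a rough domain we define the normal derivative through a conformal map. There are then two difficulties. First, no parametrix is available to compute the correlation. We avoid this by continuing it analytically to an imaginary frequency, where the equation is $\Delta g=\tau^2g$ and the maximum principle applies. The continuation is a form of finite propagation speed, obtained from the Phragm\'en--Lindel\"of principle as in Sikora \cite{Sikora}.

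Second, \eqref{eq:heur} deteriorates as the boundary gets larger. At imaginary frequency, however, the correlation is positive, so we may discard all of the boundary except a part that is visible along one beam of parallel lines. Visible parts of quasicircles and of continuous graphs were shown to have dimension one in \cite{JJMO}, whereas for general compact sets they can have dimension $3/2$ in every direction \cite{Orponen}. We prove the quantitative statement that we need in Section \ref{sec:geometry}.

\section{Statement of the main estimate}
Choose Cartesian coordinates and numbers $a>0$, $0<b\leq1/4$ such that
\begin{equation}\label{eq:rect}
[-a,a]\times[-b,b]\subset\Omega.
\end{equation}
For $|y|\leq b$, the horizontal chord through $(0,y)$ ends at the points
\[
p_\pm(y)=(\pm f_\pm(y),y)\in\partial\Omega,\qquad f_\pm(y)=\min\{t>0:(\pm t,y)\notin\Omega\}.
\]
The functions $f_\pm$ are bounded but need not be continuous. Let $\mathcal{I}_n$ be the division of $[-b,b]$ into $2^n$ closed intervals of length $w_n=2^{1-n}b$. With $\osc_If=\sup_If-\inf_If$, define
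\[
V_n=\sum_{I\in\mathcal{I}_n}(\osc_If_++\osc_If_-),\qquad V(\tau)=1+V_{\lceil\log_2\tau\rceil}.
\]
Adjacent intervals share an endpoint, so $V_n$ is nondecreasing in $n$.

\begin{theorem}\label{thm:beam}
Let $\Omega$ be finitely connected, and fix a rectangle \eqref{eq:rect} and $0<\varepsilon\leq1$. Then for all large $\tau$,
\[
N^*(\tau^{1+\varepsilon})\gg\frac{\tau^{1/2}}{V(\tau)^7(\log\tau)^{12}}.
\]
\end{theorem}

Note that $V(\tau)$ involves the boundary only at the two ends of a single beam, which may be as narrow as we please.

\section{Notation and preliminary lemmas}
\subsection{Notation}
From now on $\Omega$ is finitely connected and $\tau$ is large. Implied constants may depend on $\Omega$, on $\varepsilon$, and on other data declared to be fixed, but not on the eigenbasis. Inner products and norms are those of $L^2(\Omega)$.

Every point of $\partial\Omega$ lies in a nondegenerate continuum in the complement, and so is regular for the Dirichlet problem. In particular $u_j$ is continuous on $\overline\Omega$ and vanishes on $\partial\Omega$. The same holds for the Dirichlet resolvent $(s^2-\Delta)^{-1}h$ of any bounded function $h$, for $s\geq0$.

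By Koebe's theorem there is a conformal map $\phi:\Sigma\to\Omega$, where $\Sigma$ is a bounded domain whose boundary consists of finitely many disjoint circles. For almost every $\theta\in\partial\Sigma$ it has a nontangential limit $\phi(\theta)\in\partial\Omega$. Let $\theta_t$ be the point at distance $t$ from $\theta$ along the inner normal, and let $\delta_\Sigma$ be the distance to $\partial\Sigma$. The Green function $G$ of $-\Delta$ on $\Sigma$ and the Poisson kernel $P$ satisfy the standard bounds \cite[Chapter 6]{CZ}
\begin{equation}\label{eq:green}
G(\zeta,\xi)\asymp\log\Big(1+\frac{\delta_\Sigma(\zeta)\delta_\Sigma(\xi)}{|\zeta-\xi|^2}\Big),\qquad
P(\xi,\theta)=\lim_{t\to0}\frac{G(\theta_t,\xi)}t\asymp\frac{\delta_\Sigma(\xi)}{|\xi-\theta|^2}.
\end{equation}

\subsection{The normal derivative}
Put $U_j=u_j\circ\phi$ and $q_j=\lambda_j^2|\phi'|^2U_j$. Since $\Omega$ has finite area, $q_j\in L^1(\Sigma)$. By conformal invariance of the Green function, $U_j(\zeta)=\int_\Sigma G(\zeta,\xi)q_j(\xi)\,d\xi$. Define
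\[
v_j(\theta)=\int_\Sigma P(\xi,\theta)q_j(\xi)\,d\xi.
\]
As $\int_{\partial\Sigma}P(\xi,\theta)\,d\theta=1$, the integral converges absolutely for almost every $\theta$, and $v_j\in L^1(\partial\Sigma)$.

\begin{lemma}\label{lem:normal}
At every point $\theta$ of absolute convergence, $U_j(\theta_t)/t\to v_j(\theta)$ as $t\to0$.
\end{lemma}
\begin{proof}
Constants in this proof may depend on $j$. Let $B_t$ and $B_t'$ be the discs about $\theta_t$ of radii $t/4$ and $t/2$. For $\xi\notin B_t$ we have $|\xi-\theta|\leq5|\xi-\theta_t|$, so $G(\theta_t,\xi)/t\ll P(\xi,\theta)$ by \eqref{eq:green}. By dominated convergence, the contribution of $\Sigma\setminus B_t$ to $U_j(\theta_t)/t$ tends to $v_j(\theta)$.

On $B_t'$, Koebe's distortion theorem and Cauchy's estimate give $|\phi'|\asymp|\phi'(\theta_t)|\ll1/t$. The interior estimate for $\Delta U_j+\lambda_j^2|\phi'|^2U_j=0$ therefore gives $\sup_{B_t}|U_j|\ll t^{-2}\int_{B_t'}|U_j|$, and the same inequality follows for $q_j$. By \eqref{eq:green} we have $\int_{B_t}G(\theta_t,\xi)\,d\xi\ll t^2$, and $P(\xi,\theta)\gg1/t$ on $B_t'$. So $B_t$ contributes
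\[
\ll\frac1t\int_{B_t'}|q_j|\ll\int_{B_t'}P(\xi,\theta)|q_j(\xi)|\,d\xi,
\]
which tends to zero.
\end{proof}

We identify $\partial\Sigma$ with an interval by running through its circles one after another. The next lemma replaces the Euler characteristic argument of \cite{GRS,JZ}.

\begin{lemma}\label{lem:signs}
One can partition $\partial\Sigma$ into $O(N(u_j))$ intervals, on each of which either $v_j\geq0$ almost everywhere or $v_j\leq0$ almost everywhere.
\end{lemma}
\begin{proof}
Fix one circle, and let $Z$ be the set of its points at which the integral for $v_j$ converges absolutely and is nonzero. By Lemma \ref{lem:normal}, for $\theta\in Z$ the points $\theta_t$ with $t$ small lie in a single nodal domain $D(\theta)$ of $U_j$, on which $U_j$ has the sign of $v_j(\theta)$.

Take an increasing sequence in $Z$ along which $v_j$ alternates in sign, and list the corresponding domains. Consecutive entries are distinct. The list has no subsequence $D,D',D,D'$ with $D\neq D'$, since that would give two disjoint arcs on one side of the circle with interlacing endpoints. A sequence on $N$ symbols with these two properties has length at most $2N-1$ \cite{DS}.

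Let $m(\theta)$ be the greatest length of such an alternating sequence with all terms at most $\theta$. Then $m$ is nondecreasing and takes at most $2N(u_j)$ values. If $\theta\in Z$, a longest sequence ends with the sign of $v_j(\theta)$, for otherwise we could append $\theta$. Hence $m(\theta')>m(\theta)$ whenever $\theta'>\theta$ is a point of $Z$ of the opposite sign. The level sets of $m$ are the required intervals.
\end{proof}

\subsection{Solutions at imaginary frequency}
For $F\in L^\infty(\partial\Sigma)$, let $H_0F$ be the Poisson integral of $F$, transplanted to $\Omega$ by $\phi$. For $s>0$ set
\[
H_sF=H_0F-s^2(s^2-\Delta)^{-1}H_0F.
\]
Then $\Delta H_sF=s^2H_sF$, and $H_sF-H_0F$ tends to zero at $\partial\Omega$. By the maximum principle,
\begin{equation}\label{eq:positive}
0\leq H_sF\leq H_0F\qquad\text{if }F\geq0.
\end{equation}
Fubini's theorem gives $\lambda_j^2\langle H_0F,u_j\rangle=\int Fv_j$, and therefore
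\begin{equation}\label{eq:coeff}
\langle H_sF,u_j\rangle=\frac1{s^2+\lambda_j^2}\int_{\partial\Sigma}Fv_j\qquad(s\geq0).
\end{equation}
If $g\in C(\overline\Omega)$, then $H_0(g\circ\phi)$ is the classical solution of the Dirichlet problem with data $g$, because a bounded harmonic function on $\Sigma$ is the Poisson integral of its boundary values. Using the maximum principle again,
\begin{equation}\label{eq:reproduce}
H_s(g\circ\phi)=g\qquad\text{if }g\in C(\overline\Omega)\text{ and }\Delta g=s^2g\text{ in }\Omega.
\end{equation}

Tile the plane by half-open squares of side $1/\tau$, and let $\mathcal{Q}$ be the set of those that meet $\partial\Omega$. Thus $|\mathcal{Q}|\ll\tau^2$. For $Q\in\mathcal{Q}$, let $c_Q$ be its center, let $F_Q$ be the indicator function of $\{\theta:\phi(\theta)\in Q\}$, and write $H_Q=H_\tau F_Q$.

\begin{lemma}\label{lem:HQ}
For $s>0$ and $x\in\Omega$,
\begin{equation}\label{eq:decay}
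0\leq H_sF_Q(x)\leq e^{s/\tau-s|x-c_Q|}.
\end{equation}
If $g\in C(\mathbb{R}^2)$ is nonnegative and $\Delta g=\tau^2g$ in $\Omega$, then for $x\in\Omega$,
\begin{equation}\label{eq:test}
g(x)\leq\sum_{Q\in\mathcal{Q}}H_Q(x)\sup_Qg.
\end{equation}
\end{lemma}
\begin{proof}
For a unit vector $\sigma$, the function $z\mapsto\exp(s/\tau+s\sigma\cdot(z-c_Q))$ is a positive solution of $\Delta g=s^2g$ and is at least $1$ on $Q$. It majorizes $H_sF_Q$ by \eqref{eq:positive} and \eqref{eq:reproduce}. Taking $\sigma$ in the direction of $c_Q-x$ gives \eqref{eq:decay}. In the same way, \eqref{eq:test} follows from $g\circ\phi\leq\sum_QF_Q\sup_Qg$.
\end{proof}

\section{Initial reductions}
Fix $r_0>0$. For $\mathcal{A}\subset\mathcal{Q}$ we define the correlation sum
\[
S(\mathcal{A})=\sum_{\substack{Q,Q'\in\mathcal{A}\\|c_Q-c_{Q'}|\geq r_0}}e^{\tau|c_Q-c_{Q'}|}\langle H_Q,H_{Q'}\rangle.
\]
Its terms are nonnegative and make no reference to eigenfunctions. The aim of this section is the following inequality.

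\begin{proposition}\label{prop:upper}
For every $\mathcal{A}\subset\mathcal{Q}$,
\[
S(\mathcal{A})\ll\frac{|\mathcal{A}|}{\tau}\,N^*(\tau^{1+\varepsilon})(\log\tau)^2.
\]
\end{proposition}

\begin{lemma}[From imaginary to real frequencies]\label{lem:continuation}
If $|c_Q-c_{Q'}|\geq r_0$, then
\[
e^{\tau|c_Q-c_{Q'}|}\langle H_Q,H_{Q'}\rangle\ll\tau\sum_{\lambda_j\leq\tau^{1+\varepsilon}}|\langle H_Q,u_j\rangle\langle H_{Q'},u_j\rangle|+\tau^{-10}.
\]
\end{lemma}
\begin{proof}
For $\lambda>0$ and complex $z\neq0$ we have
\begin{equation}\label{eq:elementary}
|z^2+\lambda^2|\geq\frac{|\operatorname{Re}z|}{9|z|}(|z|+\lambda)^2.
\end{equation}
This is clear when $\lambda\geq2|z|$. Otherwise it holds because one of $|z\pm i\lambda|$ is at least $|z|$ and the other is at least $|\operatorname{Re}z|$.

Put $r=|c_Q-c_{Q'}|-2/\tau$, so that $r_0/2\leq r\ll1$, and let
\[
\Phi(z)=\sum_j\frac{\gamma_j}{(z^2+\lambda_j^2)^2},\qquad\gamma_j=\int F_Qv_j\int F_{Q'}v_j.
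\]
By \eqref{eq:coeff} with $s=0$, we have $\sum_j|\gamma_j|\lambda_j^{-4}<\infty$. So \eqref{eq:elementary} shows that $\Phi$ is holomorphic for $\operatorname{Re}z>0$, and that its series is absolutely $O(|z|^2)$ for $\operatorname{Re}z\geq1$. For real $s>0$, Parseval's identity and \eqref{eq:decay} give
\[
0\leq\Phi(s)=\langle H_sF_Q,H_sF_{Q'}\rangle\leq|\Omega|e^{-rs}.
\]
Thus $z^{-2}e^{rz}\Phi(z)$ has exponential type in $\operatorname{Re}z\geq1$, and is bounded on the line $\operatorname{Re}z=1$ and on the ray $[1,\infty)$. By the Phragm\'en--Lindel\"of principle in each of the two quadrants, it is bounded in the whole half-plane.

Fix an integer $A\geq3$, and let
\[
\chi(z)=\Big(\frac z\tau\Big)^2\Big(\frac{2\tau}{z+\tau}\Big)^{A+2}.
\]
Since $\chi(\tau)=1$ and $\chi$ decays like $|z|^{-A}$, Cauchy's formula and termwise integration give
\[
e^{r\tau}\Phi(\tau)=\sum_j\gamma_jW_j,\qquad W_j=\frac1{2\pi i}\int_{1-i\infty}^{1+i\infty}\frac{\chi(z)e^{rz}\,dz}{(\tau-z)(z^2+\lambda_j^2)^2}.
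\]

In $W_j$ we shift the line to $\operatorname{Re}z=-\tau/2$, passing double poles at $\pm i\lambda_j$. On the circles of radius $\frac12\min(1,\lambda_1)$ about these poles,
\[
|z|\asymp\lambda_j,\qquad|z^2+\lambda_j^2|\asymp\lambda_j,\qquad|z\pm\tau|\asymp\tau+\lambda_j,\qquad e^{rz}\ll1.
\]
So the residues are $O(\tau^A(\tau+\lambda_j)^{-A-3})$. On the new line we have $|z+\tau|=|z|\leq|\tau-z|$, and by \eqref{eq:elementary} the integral there is
\[
\ll\frac{e^{-r\tau/2}}{(\tau+\lambda_j)^4}\int_{\operatorname{Re}z=-\tau/2}\Big(\frac\tau{|z|}\Big)^{A-2}\frac{|dz|}{|z|}\ll\frac{e^{-r\tau/2}}{(\tau+\lambda_j)^4}.
\]
Together with \eqref{eq:coeff}, these bounds give
\[
\gamma_jW_j\ll|\langle H_Q,u_j\rangle\langle H_{Q'},u_j\rangle|\Big(\tau\Big(1+\frac{\lambda_j}\tau\Big)^{1-A}+e^{-r_0\tau/4}\Big).
\]
Take $A\geq1+11/\varepsilon$. The last factor is always $O(\tau)$, and is $O(\tau^{-10})$ when $\lambda_j>\tau^{1+\varepsilon}$. Since $\|H_Q\|\,\|H_{Q'}\|\ll1$, the terms with $\lambda_j>\tau^{1+\varepsilon}$ contribute $O(\tau^{-10})$ in total.
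\end{proof}

The intervals of Lemma \ref{lem:signs} depend on $j$. We remove this dependence by the dyadic decomposition of Rademacher and Menshov.

\begin{lemma}[Mean square of the boundary flux]\label{lem:RM}
For every $\mathcal{A}\subset\mathcal{Q}$,
\[
\sum_{\lambda_j\leq\tau^{1+\varepsilon}}\Big(\sum_{Q\in\mathcal{A}}|\langle H_Q,u_j\rangle|\Big)^2\ll\frac{|\mathcal{A}|}{\tau^2}\,N^*(\tau^{1+\varepsilon})(\log\tau)^2.
\]
\end{lemma}
\begin{proof}
For measurable $X\subset\partial\Sigma$ put $\omega(X)=\int_\Omega H_\tau1_X$. By \eqref{eq:positive}, $\omega$ is a finite absolutely continuous measure, and
\begin{equation}\label{eq:omega}
\|H_\tau F\|^2\leq\omega(X)\qquad\text{whenever }|F|\leq1_X.
\end{equation}
Define $E$ by $1_E=\sum_{Q\in\mathcal{A}}F_Q$. Then $\omega(E)\ll|\mathcal{A}|\tau^{-2}$ by \eqref{eq:decay}, and by \eqref{eq:coeff},
\[
\sum_{Q\in\mathcal{A}}|\langle H_Q,u_j\rangle|\leq\beta_j:=\frac1{\tau^2+\lambda_j^2}\int_E|v_j|.
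\]

Let $J$ be the number of $\lambda_j\leq\tau^{1+\varepsilon}$. Comparison with a square containing $\Omega$ gives $J\ll\tau^4$, so there is $n\ll\log\tau$ with $2^n\geq J$. Choose nested partitions $\mathcal{D}_0,\ldots,\mathcal{D}_n$ of $\partial\Sigma$, where $\mathcal{D}_m$ consists of $2^m$ intervals $I$ with $\omega(E\cap I)=2^{-m}\omega(E)$.

For each $j\leq J$, Lemma \ref{lem:signs} gives at most $M$ intervals of constant sign, where $M\ll N^*(\tau^{1+\varepsilon})$. Each is a disjoint union of at most two members of every $\mathcal{D}_m$ and a remainder covered by two members of $\mathcal{D}_n$. Apply Cauchy--Schwarz at each level, and apply \eqref{eq:omega} to $1_E\operatorname{sgn}v_j$ restricted to the union of the remainders. This yields
\[
\beta_j\leq\sum_{m=0}^n\Big(2M\sum_{I\in\mathcal{D}_m}\langle H_\tau1_{E\cap I},u_j\rangle^2\Big)^{1/2}+\big(2M2^{-n}\omega(E)\big)^{1/2}.
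\]
For every $m$, Bessel's inequality and \eqref{eq:omega} give $\sum_j\sum_{I\in\mathcal{D}_m}\langle H_\tau1_{E\cap I},u_j\rangle^2\leq\omega(E)$. By the triangle inequality in $\ell^2$, we conclude that $\sum_{j\leq J}\beta_j^2\leq2(n+2)^2M\omega(E)$.
\end{proof}

Proposition \ref{prop:upper} follows on summing Lemma \ref{lem:continuation} over $Q,Q'$ and applying Lemma \ref{lem:RM}. The error $|\mathcal{A}|^2\tau^{-10}$ is absorbed because $|\mathcal{A}|\ll\tau^2$.

\section{Lower bounds through the maximum principle}
We now bound $S(\mathcal{A})$ from below by inserting explicit solutions into \eqref{eq:test}.

\subsection{Plane waves, and proof of Theorem \ref{thm:box}}
Choose $r_0$ so that $\Omega$ contains a disc of radius $3r_0$, and let $B$ be the concentric disc of radius $r_0$. For a unit vector $\sigma$, apply \eqref{eq:test} to the two functions $g(z)=e^{\pm\tau\sigma\cdot z}$ and multiply. Averaging the result over $\sigma$ gives
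\[
1\ll\sum_{Q,Q'\in\mathcal{Q}}I_0(\tau|c_Q-c_{Q'}|)H_Q(x)H_{Q'}(x),
\]
where $I_0(t)=J_0(it)\ll(1+t)^{-1/2}e^t$. For $x\in B$, the pairs with $|c_Q-c_{Q'}|<r_0$ contribute $O(\tau^4e^{-3r_0\tau})$, by \eqref{eq:decay}. Integrating over $B$, we get $S(\mathcal{Q})\gg\tau^{1/2}$. Proposition \ref{prop:upper} then shows that
\[
N^*(\tau^{1+\varepsilon})\gg\frac{\tau^{3/2}}{|\mathcal{Q}|(\log\tau)^2}.
\]
Since $|\mathcal{Q}|\ll\tau^{d+\varepsilon}$ and $\varepsilon$ is arbitrary, this proves Theorem \ref{thm:box}.

\subsection{Selection of chords}
We turn to Theorem \ref{thm:beam}. Fix the rectangle \eqref{eq:rect}, and set
\[
n=\lceil\log_2\tau\rceil,\qquad L=\frac{24(n+1)V(\tau)}b,\qquad\eta=\frac{5\log\tau}\tau,\qquad\rho=300L^2\eta,\qquad c_0=\frac{\min(a,b)}8.
\]

\begin{lemma}\label{lem:cone}
There is a set $Y\subset[-b/2,b/2]$ of measure at least $b/2$ such that
\begin{equation}\label{eq:cone}
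|f_\pm(y')-f_\pm(y)|\leq L\big(|y'-y|+\tau^{-1}\big)\qquad(y\in Y,\ |y'|\leq b).
\end{equation}
\end{lemma}
\begin{proof}
For $0\leq m\leq n$, call $I\in\mathcal{I}_m$ bad if $\osc_If_++\osc_If_->Lw_m/4$. The bad intervals of one level have total length at most $4V(\tau)/L$. Obtain $Y$ from $[-b/2,b/2]$ by removing every bad interval and its neighbors of the same level. This removes measure at most $12(n+1)V(\tau)/L=b/2$.

Given $y\in Y$ and $y'$, take the largest $m\leq n$ with $w_m\geq|y'-y|$. Then $w_m\leq2(|y'-y|+\tau^{-1})$. The points $y,y'$ lie in equal or adjacent members of $\mathcal{I}_m$, neither of which is bad. So $|f_\pm(y')-f_\pm(y)|\leq Lw_m/2$.
\end{proof}

\subsection{Point sources}
For $p\in\partial\Omega$ let $\mathcal{A}_p=\{Q\in\mathcal{Q}:|c_Q-p|\leq\rho\}$. The next lemma says that the squares near the end of a selected chord radiate along it at least as strongly as a point source in the free plane.

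\begin{lemma}\label{lem:source}
Let $y\in Y$, and let $p$ be $p_+(y)$ or $p_-(y)$. If $x=(x_1,x_2)$ satisfies $|x_1|\leq a/2$ and $|x_2-y|\leq c_0/L$, then
\[
\sum_{Q\in\mathcal{A}_p}e^{\tau|x-c_Q|}H_Q(x)\gg\tau^{-1/2}.
\]
\end{lemma}
\begin{proof}
By symmetry we take $p=p_+(y)$. The components of $\mathbb{R}^2\setminus\Omega$ have diameter bounded below. So for $0<r\leq1/\tau$ we can choose, measurably in $r$, a point $z(r)\notin\Omega$ with $|z(r)-p|=r$. Let
\[
g(z)=\tau\int_0^{1/\tau}K_0(\tau|z-z(r)|)\,dr,
\]
where $K_0$ is the modified Bessel function. Recall that $K_0$ is positive and decreasing, has a logarithmic singularity at $0$, and is $\asymp t^{-1/2}e^{-t}$ for $t\geq1$. The measure defining $g$ gives mass at most $2\tau t$ to any disc of radius $t$, so $g$ is continuous on $\mathbb{R}^2$. It satisfies $\Delta g=\tau^2g$ in $\Omega$. Moreover,
\[
g(z)\leq\int_0^1K_0\big(\big|\tau|z-p|-s\big|\big)\,ds\ll e^{-\tau|z-p|},\qquad
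g(x)\geq K_0(\tau|x-p|+1)\gg\tau^{-1/2}e^{-\tau|x-p|}.
\]
Write $\mathcal{E}(z)=|x-z|+|z-p|-|x-p|\geq0$. Then \eqref{eq:test} gives
\[
\tau^{-1/2}\ll\sum_{Q\in\mathcal{Q}}e^{-\tau\mathcal{E}(c_Q)}\,e^{\tau|x-c_Q|}H_Q(x).
\]
By \eqref{eq:decay}, the squares with $\mathcal{E}(c_Q)>\eta$ contribute $O(\tau^{-3})$. It remains to show that every other square belongs to $\mathcal{A}_p$.

Such a square contains a point $z\in\partial\Omega$, and $\mathcal{E}(z)\leq2\eta$. Put $t=|z-p|$ and $\sigma=(x-p)/|x-p|$. Since $p_1-x_1\geq a/2$, we have $|\sigma_2|\leq1/(4L)$ and $\sigma_1\leq-1/2$. From $|x-z|\geq\sigma\cdot(x-z)$ we get $t-\sigma\cdot(z-p)\leq2\eta$. Hence
\[
z=p+t\sigma+h,\qquad|h|^2=2t\big(t-\sigma\cdot(z-p)\big)\leq4t\eta.
\]
Also $t\leq|x-p|+2\eta$. So $z$ is within $O(\sqrt\eta)$ of the segment $[p,x]$, and for large $\tau$ it satisfies $|z_2|\leq b$ and $z_1\geq-a$. As $z\notin\Omega$, this forces $z_1\geq f_+(z_2)$. Now \eqref{eq:cone} gives
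\[
\frac t2-|h|\leq p_1-z_1\leq L\big(|z_2-y|+\tau^{-1}\big)\leq\frac t4+L|h|+\frac L\tau.
\]
Thus $t\leq16L\sqrt{t\eta}+4L\eta$, which implies $t\leq289L^2\eta$. Therefore $|c_Q-p|\leq t+\tau^{-1}\leq\rho$.
\end{proof}

\section{Completion of the proof of Theorem \ref{thm:beam}}
We have $L\asymp V(\tau)\log\tau$. If $\rho>\tau^{-1/2}$, then $V(\tau)^2(\log\tau)^3\gg\tau^{1/2}$, and the theorem follows from $N^*\geq1$. So assume that $\rho\leq\tau^{-1/2}$, which implies $L\leq\tau^{1/4}$. We take $r_0=a$ in the definition of $S$.

Let $y,y'\in Y$ satisfy
\begin{equation}\label{eq:close}
|y-y'|\leq\frac{c_0}{2L},
\end{equation}
and put $p=p_+(y)$, $p'=p_-(y')$. Let $T$ be the set of points $x$ with $|x_1|\leq a/2$ whose vertical distance to the segment $[p',p]$ is at most $\tau^{-1/2}$. This set has area $2a\tau^{-1/2}$, and Lemma \ref{lem:source} applies at each of its points to both $p$ and $p'$.

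Suppose that $x\in T$, $Q\in\mathcal{A}_p$ and $Q'\in\mathcal{A}_{p'}$. Then $|c_Q-c_{Q'}|\geq a$. The points $c_{Q'},x,c_Q$ lie within $\tau^{-1/2}$ of the line through $p'$ and $p$. Their projections to that line occur in this order, at distances at least $a/4$ from one another. By Pythagoras,
\[
|x-c_Q|+|x-c_{Q'}|\leq|c_Q-c_{Q'}|+O(\tau^{-1}).
\]
As $H_QH_{Q'}\geq0$, we may restrict the inner products to $T$, and we find that
\begin{multline}\label{eq:pair}
\sum_{Q\in\mathcal{A}_p}\sum_{Q'\in\mathcal{A}_{p'}}e^{\tau|c_Q-c_{Q'}|}\langle H_Q,H_{Q'}\rangle\\
\gg\int_T\Big(\sum_{Q\in\mathcal{A}_p}e^{\tau|x-c_Q|}H_Q(x)\Big)\Big(\sum_{Q'\in\mathcal{A}_{p'}}e^{\tau|x-c_{Q'}|}H_{Q'}(x)\Big)dx\gg\tau^{-3/2}.
\end{multline}

Let $Y_0$ be a maximal $3\rho$-separated subset of $Y$, so that $|Y_0|\asymp\rho^{-1}$. The sets $\mathcal{A}_{p_\pm(y)}$ with $y\in Y_0$ are pairwise disjoint, and each has $O((\tau\rho)^2)$ elements. Their union $\mathcal{A}$ therefore satisfies $|\mathcal{A}|\ll\tau^2\rho$. Dividing $[-b/2,b/2]$ into $O(L)$ intervals of length at most $c_0/(2L)$ and using Cauchy--Schwarz, we see that $\gg\rho^{-2}L^{-1}$ pairs $(y,y')\in Y_0^2$ satisfy \eqref{eq:close}. Summing \eqref{eq:pair} over them gives $S(\mathcal{A})\gg\tau^{-3/2}\rho^{-2}L^{-1}$. By Proposition \ref{prop:upper},
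\[
N^*(\tau^{1+\varepsilon})\gg\frac{\tau S(\mathcal{A})}{|\mathcal{A}|(\log\tau)^2}\gg\frac{\tau^{1/2}}{(\tau\rho)^3L(\log\tau)^2}\gg\frac{\tau^{1/2}}{L^7(\log\tau)^5}.
\]
This is the bound claimed in Theorem \ref{thm:beam}.

\section{Nodal domains for the three classes of domains}\label{sec:geometry}
It remains to bound $V(\tau)$ for the domains of Theorem \ref{thm:main}. Let $f$ be $f_+$ or $f_-$. We say that an interval $I\subset[-b,b]$ \emph{carries a channel of length $\ell>0$} if there are a number $s$ and points $y_1<\cdots<y_5$ of $I$ with
\begin{equation}\label{eq:channel}
f(y_2),\,f(y_4)\leq s,\qquad f(y_1),\,f(y_3),\,f(y_5)>s+\ell.
\end{equation}

\begin{lemma}\label{lem:channel}
Let $\Omega$ be as in Theorem \ref{thm:main}. One can choose the rectangle \eqref{eq:rect} and a constant $K$ so that no interval of length $w$ carries a channel of length $Kw\log(1/w)$.
\end{lemma}
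\begin{proof}
We first choose the coordinates. In the H\"older case we put the origin at $x_0$. In the other two cases we arrange the following property, for some $\ell_0,c_1>0$.
\begin{itemize}
\item[($*$)] Each point of $\partial\Omega$ in the strip $|y|\leq b$ is an endpoint of a segment of length $\ell_0$ in $\mathbb{R}^2\setminus\Omega$ whose unit direction $\sigma$ has $|\sigma_2|\geq c_1$.
\end{itemize}
If the boundary is continuous, then by compactness there are exterior segments of a fixed length using only finitely many directions, and we take the horizontal axis parallel to none of them. If $\Omega$ is star-shaped about $o$, we use the segments pointing away from $o$, and choose a closed strip that misses $o$.

In every case, by avoiding finitely many further directions and decreasing $b$, we may assume that no component of $\mathbb{R}^2\setminus\Omega$ is contained in the strip. Then a closed curve lying in both $\Omega$ and the strip has winding number zero about every point outside $\Omega$. Where $(*)$ is used, we also assume that $2b<c_1\ell_0$.

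Now suppose that \eqref{eq:channel} holds in an interval of length $w$, say for $f=f_+$. Let $R=[s,s+\ell]\times[y_1,y_5]$. The three segments $[0,s+\ell]\times\{y_i\}$, $i=1,3,5$, lie in $\Omega$. We claim that no curve in $\Omega\cap R$ joins the line $y=y_3$ to the line $y=y_1$. Indeed, such a curve could be closed up along two of these segments and along $\{0\}\times[y_1,y_3]$. The closed curve would cross the leftward horizontal ray from $p_+(y_2)$ exactly once, and so would wind around $p_+(y_2)\notin\Omega$. The same argument applies with $y_5$ in place of $y_1$. In particular, for every $t\in[s,s+\ell]$ the segment $\{t\}\times[y_1,y_3]$ contains a point of $\partial\Omega$.

If $(*)$ holds, take such a point with $t=s+\ell/2$. Its exterior segment reaches the line $y=y_1$ or $y=y_3$ within distance $w/c_1$. It cannot do so inside $R$, and hence $\ell<2w/c_1$.

Suppose finally that $\Omega$ is a H\"older domain. Let $\Gamma$ be a quasihyperbolic geodesic from the origin to $(s+\ell/2,y_3)$, which exists by \cite{GO}, parametrized by quasihyperbolic length $t$. Its Euclidean speed is $\delta(\Gamma(t))$, which is at most $e^{(C'-t)/C}$ by \eqref{eq:holder}. On $\Omega\cap R$ we have $\delta\leq w$. Followed backward from its endpoint, $\Gamma$ must by the claim leave $R$ through a vertical side, so its part in $R$ has Euclidean length at least $\ell/2$. Therefore
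\[
\frac\ell2\leq\int_0^\infty\min\big(w,e^{(C'-t)/C}\big)\,dt\ll w\log(1/w).
\]
Since $w\leq1/2$, a sufficiently large $K$ works in all cases.
\end{proof}

Fix the rectangle given by Lemma \ref{lem:channel}. Let $n\geq0$, $m\geq1$ and $I\in\mathcal{I}_n$, and put $\ell=Kw_n\log(1/w_n)$. To each $I'\in\mathcal{I}_{n+m}$ contained in $I$, attach the set
\[
\{s:\inf\nolimits_{I'}f<s<\sup\nolimits_{I'}f-\ell\}\subset(\inf\nolimits_If,\sup\nolimits_If),
\]
whose measure is at least $\osc_{I'}f-\ell$. No $s$ belongs to nine of these sets. Otherwise five of the nine intervals $I'$ would be pairwise disjoint, and choosing one point from each would give \eqref{eq:channel}. It follows that
\[
\sum_{I'\subset I}\osc_{I'}f\leq8\osc_If+2^m\ell.
\]
Summing over $I$ and over the two choices of $f$, we get
\[
V_{n+m}\leq8V_n+O\big(2^m(n+1)\big).
\]
Applying this with $n=0,m,\ldots,m^2-m$ gives $V_{m^2}\ll m^216^m$. As $V_n$ is nondecreasing, we conclude that
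\[
V(\tau)\leq\exp\big(O(\sqrt{\log\tau})\big).
\]
Theorem \ref{thm:beam} now yields $N^*(\tau^{1+\varepsilon})\gg\tau^{1/2-\varepsilon}$ for every fixed $0<\varepsilon\leq1$. Taking $\tau=\lambda^{1/(1+\varepsilon)}$ with $\varepsilon$ small proves Theorem \ref{thm:main}.

\end{document}
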